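\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\core}{\mathfrak{c}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\msh}{\mu sh}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\fib}{fib}

\title[Symplectic cohomology from microlocal sheaves]{Symplectic cohomology of Liouville manifolds from microlocal sheaves}
\author{Claude}
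\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the category of microsheaves on the core of any stably polarized Liouville manifold, with mod $2$ coefficients, is smooth and weakly Calabi--Yau, and that its Hochschild homology and cohomology are isomorphic to symplectic cohomology. There is no Weinstein or non-degeneracy hypothesis, and no regularity assumption on the core. The wrapped Fukaya category cannot play this role: we construct simply connected Liouville manifolds with non-zero symplectic cohomology whose $\mathbb{Z}$-graded wrapped Fukaya category is zero. Their diagonal is a non-zero Lagrangian correspondence which induces the zero functor.
\end{abstract}

\maketitle

\section{Introduction}

A Lagrangian correspondence between Liouville manifolds defines a bimodule over their wrapped Fukaya categories, and in favourable cases a functor \cite{Gao}. One would like this passage to lose no information. The reason to expect this is the K\"unneth equivalence, which in \cite[\S 7.9]{Gao} assumes that the manifolds are non-degenerate, that is, satisfy Abouzaid's generation criterion \cite{Ab}. This paper determines what happens without that assumption for the most basic correspondence, the diagonal.

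\subsection{Hochschild invariants of Liouville manifolds}
Let $(X,\lambda)$ be a Liouville manifold of dimension $2n$, by which we mean the completion of a compact Liouville domain. We assume given a \emph{stable polarization}: a Lagrangian subbundle of $TX\oplus\C^{a}$, up to homotopy and stabilization. It provides $\mathbb{Z}$-gradings. The objects of the wrapped Fukaya category $\W(X)$ are the graded exact Lagrangian submanifolds which are closed or cylindrical at infinity. Coefficients are in $\kk=\mathbb{F}_{2}$.

The wrapped Floer cohomology of the diagonal in $X^{-}\times X$ is the symplectic cohomology $SH^{*}(X)$, and the endomorphisms of an identity functor form Hochschild cohomology. Following Kontsevich and Seidel \cite{Se2}, one therefore expects
\begin{equation}\label{expected}
HH_{n-*}(\W(X))\cong SH^{*}(X)\cong HH^{*}(\W(X)).
\end{equation}
Ganatra \cite{Gan} proved this for non-degenerate $X$, and showed that $\W(X)$ is then smooth and Calabi--Yau. Weinstein manifolds are non-degenerate \cite{CDGG,GPS1}. The proofs use the cocores of a handle decomposition, which a general Liouville manifold does not have.

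There is a second category attached to $X$. Let $\psi^{t}$ be the Liouville flow, and let $\core\subset X$ be the core, the compact set of points which do not escape to infinity. Shende and Nadler--Shende \cite{Sh,NS} define a category $\msh_{\core}(X)$ of microsheaves supported on $\core$. For Weinstein $X$ it is the category of modules over $\W(X)$ \cite{GPS2}, as predicted by Kontsevich \cite{Ko}. In general $\core$ is neither stratified nor isotropic. Our main result is that the consequences of non-degeneracy listed above nevertheless always hold for this category.

\begin{theorem}\label{main}
Let $X$ be any stably polarized Liouville manifold of dimension $2n$. Then $\msh_{\core}(X)$ is dualizable, so that its endofunctors have traces, and the following hold.
\begin{enumerate}[label=(\roman*)]
\item For colimit-preserving endofunctors $\Phi$ of $\msh_{\core}(X)$ there is a natural isomorphism
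\[
\Hom(\id,\Phi)\cong\Tr(\Phi)[-n].
\]
That is, $\msh_{\core}(X)$ is smooth and weakly Calabi--Yau of dimension $n$.
\item There are isomorphisms of graded vector spaces
\[
HH_{n-*}(\msh_{\core}(X))\cong SH^{*}(X)\cong HH^{*}(\msh_{\core}(X)).
\]
\end{enumerate}
\end{theorem}

The closest earlier result is due to Kuo, Shende and Zhang \cite{KSZ}. They identify the filtered symplectic cohomology of a contact type domain in a cotangent bundle with the Hochschild cohomology of its Tamarkin category. We use their formalism, and the comparison of Guillermou and Viterbo \cite{GV} on which they rely. A general $X$ embeds in a cotangent bundle only after multiplication by $\C^{m}$, and this kills symplectic cohomology. The main point of our proof is that the information survives in a short action window. For a ball $B\subset\C^{m}$, we show that the Tamarkin category of the compact set $\core\times B$ is the tensor product of $\msh_{\core}(X)$ with the Tamarkin category of $B$. We then compute the traces of both Tamarkin categories near action zero, and cancel the factor coming from $B$.

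\subsection{Vanishing of the wrapped Fukaya category}
Theorem \ref{main} cannot be obtained through the Fukaya category, for the following reason.

\begin{theorem}\label{example}
For every $n\ge2$ there is a stably polarized Liouville manifold $X$ of dimension $2n$ such that $SH^{*}(X)\neq0$ and every object of $\W(X)$ is zero. For $n\ge4$ it can be taken simply connected, so that its grading is unique.
\end{theorem}

The construction starts from the torus bundle domains of Geiges and Mitsumatsu \cite{Ge,Mi}. Cieliebak, Lazarev, Massoni and Moreno \cite{CLMM} showed that a particular subcategory of the wrapped Fukaya category of these domains fails the generation criterion. We twist the grading so that every graded Lagrangian vanishes.

\subsection{Some applications}
Theorem \ref{main} gives a criterion for the vanishing of symplectic cohomology in terms of the core. Compare \cite{EOY}, where it is shown that certain stratified, nowhere coisotropic cores force flexibility.

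\begin{corollary}\label{criterion}
For a stably polarized Liouville manifold, $SH^{*}(X)\neq0$ if and only if the core supports a non-zero microsheaf. In that case the core contains a non-empty closed subset which is invariant under the Liouville flow and involutive in the sense of \cite[Definition 6.5.1]{KS}.
\end{corollary}

\begin{corollary}\label{failure}
Let $X$ be as in Theorem \ref{example}. Then both isomorphisms in \eqref{expected} fail, and $\msh_{\core}(X)$ is not the category of modules over $\W(X)$. Moreover $\W(X^{-}\times X)\neq0$, although $\W(X^{-})\otimes\W(X)=0$.
\end{corollary}

Thus non-degeneracy cannot be dropped from the K\"unneth equivalence, and the bimodule-valued functor of \cite[Proposition 7.1]{Gao} can vanish on a non-zero category. Functors from Lagrangian correspondences in the sheaf theory of cotangent bundles are studied in \cite{GKLW}.

Section \ref{prelim} collects the sheaf theory that we need. Section \ref{micro} describes $\msh_{\core}(X)$ without sheafification. Section \ref{tamarkin} relates it to Tamarkin categories. Section \ref{floer} contains the Floer-theoretic computation and the proof of Theorem \ref{main}. Section \ref{vanishing}, in which Theorem \ref{example} is proved, can be read independently.

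\section{Sheaf-theoretic preliminaries}\label{prelim}

\subsection{Microlocal categories}
Categories are $\kk$-linear stable $\infty$-categories, $\Hom$ is the mapping complex, and $\otimes$ is Lurie's tensor product of presentable categories. We write $\End(\mathcal{S})$ for the colimit-preserving endofunctors of $\mathcal{S}$. If $\mathcal{S}$ is dualizable, the trace $\Tr\colon\End(\mathcal{S})\to D(\kk)$ preserves colimits, and
\[
HH_{j}(\mathcal{S})=H^{-j}\Tr(\id),\qquad HH^{j}(\mathcal{S})=H^{j}\Hom(\id,\id).
\]

Let $\Sh(M)$ be the category of sheaves of complexes on a manifold $M$, and let $SS$ denote the microsupport \cite{KS}; see \cite{RS} for unbounded complexes. For an open conic set $\Omega\subset T^{*}M$ put
\[
\Sh(\Omega)=\Sh(M)/\{F: SS(F)\cap\Omega=\varnothing\}.
\]
Its objects have microsupports in $\Omega$. For a closed conic set $Z\subset\Omega$, let $\Sh_{Z}(\Omega)$ be the full subcategory of objects with microsupport in $Z$. For open conic $O\subset\Omega$ we abbreviate $\Sh_{Z\cap O}(O)$ to $\Sh_{Z}(O)$. We use the following facts from \cite{Zh}, see also \cite{KSZ}.

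\begin{enumerate}[label=(S\arabic*)]
\item $\Sh_{Z}(\Omega)\subset\Sh(\Omega)$ is closed under limits and colimits. Hence the inclusion has both adjoints, and the restriction $\Sh(\Omega)\to\Sh(\Omega\setminus Z)$ has fully faithful left and right adjoints.
\item The external product gives $\Sh(\Omega)\otimes\Sh(\Omega')\simeq\Sh(\Omega\times\Omega')$.
\end{enumerate}
By (S1), $\Sh_{Z}(\Omega)$ is a retract of the dualizable category $\Sh(M)$ through colimit-preserving functors. It is therefore dualizable.

\begin{lemma}\label{formal}
\begin{enumerate}[label=(\roman*)]
\item $\Sh_{Z}(\Omega)\otimes\Sh_{Z'}(\Omega')\simeq\Sh_{Z\times Z'}(\Omega\times\Omega')$.
\item If $\Omega$ is the increasing union of open conic sets $\Omega_{i}$, then $\Sh_{Z}(\Omega)\simeq\varprojlim\Sh_{Z}(\Omega_{i})$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $Q$ and $Q'$ be the projections onto the two subcategories given by the left adjoints. The fibre of $\id\to Q$ is the restriction to $\Omega\setminus Z$ followed by its fully faithful left adjoint. By (S2), an object is thus fixed by $Q\otimes\id$ exactly when it vanishes on $(\Omega\setminus Z)\times\Omega'$. The same applies to $\id\otimes Q'$. So the image of $Q\otimes Q'$ consists of the objects with microsupport in $Z\times Z'$.

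(ii) The support condition is local, so we may take $Z=\Omega$. The functor to the limit is conservative. Its left adjoint sends $(F_{i})$ to $\varinjlim l_{i}F_{i}$, where $l_{i}$ is left adjoint to the restriction to $\Omega_{i}$. For $i\ge j$, the restriction of $l_{i}F_{i}$ to $\Omega_{j}$ is $F_{j}$. Hence the unit is an isomorphism, and the functor is an equivalence.
\end{proof}

\subsection{Contact isotopies}
We identify subsets of the cosphere bundle $S^{*}M$ with conic subsets of $T^{*}M\setminus0$, and contact Hamiltonians with homogeneous functions of degree one. Let $\Omega\subset S^{*}M$ be open, and let $\varphi_{s}$, $s\in\R$, be a contact isotopy of $\Omega$ with $\varphi_{0}=\id$ and Hamiltonian $h_{s}$. We do not assume that it has compact support or extends to $S^{*}M$. Write $(s,\sigma)$ for the coordinates on $T^{*}\R$, and put $\Gamma=\{\sigma+h_{s}=0\}\subset\Omega\times T^{*}\R$.

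\begin{lemma}\label{gks}
For every $s$, the restriction $ev_{s}\colon\Sh_{\Gamma}(\Omega\times T^{*}\R)\to\Sh(\Omega)$ to the slice at $s$ is an equivalence. Put $\tilde F=ev_{0}^{-1}F$ and $\K^{s}F=ev_{s}\tilde F$. Then $SS(\K^{s}F)=\varphi_{s}(SS(F))$, and $SS(\tilde F)$ is the part of $\Gamma$ over $\{(\varphi_{s}(p),s):p\in SS(F)\}$.
\end{lemma}
\begin{proof}
For a compactly supported isotopy of $S^{*}M$, \cite[Proposition 3.2, Theorem 3.7]{GKS} gives a kernel on $M\times M\times\R$ which is invertible for convolution relative to $\R$. It defines an autoequivalence of $\Sh(M\times\R)$ which commutes with $ev_{0}$. By \cite[Propositions 5.4.4, 5.4.14]{KS}, it moves microsupports in $(T^{*}M\setminus0)\times T^{*}\R$ by
\[
(p;s,\sigma)\mapsto\big(\varphi_{s}(p);\,s,\ \sigma-h_{s}(\varphi_{s}(p))\big),
\]
and on the slice at $s$ it moves them by $\varphi_{s}$.

In general, exhaust $\Omega$ by relatively compact open sets $\Omega_{i}$, and put
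\[
O_{i}=\{(\varphi_{s}(p);s,\sigma):p\in\Omega_{i},\ |s|<i\}.
\]
Cut off $h$ away from the trajectories which occur in $O_{i}$. The resulting autoequivalence identifies $\Sh_{\Gamma}(O_{i})$ with $\Sh_{\{\sigma=0\}}(\Omega_{i}\times T^{*}(-i,i))$. By Lemma \ref{formal}(i), the latter is the tensor product of $\Sh(\Omega_{i})$ with the local systems on an interval. So $ev_{0}\colon\Sh_{\Gamma}(O_{i})\to\Sh(\Omega_{i})$ is an equivalence, and the statements on microsupports hold over $O_{i}$. Now pass to the limit by Lemma \ref{formal}(ii). For $ev_{s}$, start the isotopy at time $s$.
\end{proof}

We call $\tilde F$ the \emph{movie} of $F$. For open $O\subset\Omega$, the functor $\K^{s}$ induces an equivalence $\Sh(O)\to\Sh(\varphi_{s}O)$.

\subsection{Continuation maps}
If a sheaf on $\R$ has microsupport in $\{\sigma\le0\}$, its stalk at $s$ equals its sections over $[s,s']$. This gives natural maps from the stalk at $s$ to the stalk at $s'$, for $s\le s'$. If $h\ge0$, all movies lie in $\Sh(\Omega)\otimes\Sh_{\{\sigma\le0\}}(T^{*}\R)$, so we obtain natural \emph{continuation maps} $\K^{s}\to\K^{s'}$.

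\begin{lemma}\label{stationary}
Let $O\subset\Omega$ be open, and suppose that $h_{s}$ vanishes on $\varphi_{s}(SS(F))\cap O$ for all $s$. Then $\K^{s}F\cong F$ in $\Sh(O)$, naturally in such $F$. If $h\ge0$, the continuation maps of $F$ are isomorphisms in $\Sh(O)$.
\end{lemma}
\begin{proof}
The movie of $F$ has microsupport in $\{\sigma=0\}$ over $O$. By Lemma \ref{formal}(i), its image in $\Sh(O)\otimes\Sh(\R)$ is constant along $\R$.
\end{proof}

\begin{lemma}\label{orthogonal}
Let $h\ge0$ be independent of $s$ and vanish on $SS(E)$. Then for every $F$, the cone of $\K^{s}F\to\K^{s'}F$ is left and right orthogonal to $E$.
\end{lemma}
\begin{proof}
Write $c$ for the continuation map. The flow fixes the zeros of $h$, so $c_{E}$ is an isomorphism and $\K^{s}E\cong E$, by Lemma \ref{stationary}. For $v\colon E\to F$ we have $c_{F}\circ\K^{s}v=\K^{s'}v\circ c_{E}$. As $\K^{s}$ and $\K^{s'}$ are equivalences, composition with $c_{F}$ is therefore an isomorphism $\Hom(\K^{s}E,\K^{s}F)\to\Hom(\K^{s}E,\K^{s'}F)$. For the other side, use maps $F\to E$ in the same way.
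\end{proof}

\section{The microsheaf category: revisited}\label{micro}

\subsection{Overview}
For $k\ge0$ consider the contact manifold
\[
\Omega=X\times T^{*}\R^{k}\times\R,\qquad \alpha=\lambda+p\,dq+dz,
\]
and its closed subset $Z=\{x\in\core,\ p=0,\ z=0\}$. We identify $\core$ with $Z\cap\{q=0\}$.

\begin{definition}
A chart for $X$ is an open, coorientation-preserving contact embedding $\Omega\subset S^{*}M$, with $M$ closed, such that the tangent spaces to the fibres of $S^{*}M\to M$ induce the given stable polarization.
\end{definition}

Let $\msh_{Z}$ be the sheafification of the presheaf of categories $O\mapsto\Sh_{Z}(O)$ on $\Omega$. In any chart, the category of \cite{Sh,NS} is
\begin{equation}\label{def}
\msh_{\core}(X)=\varinjlim_{O\supset\core}\msh_{Z}(O).
\end{equation}
The reader may take \eqref{def} as the definition. The purpose of this section is to remove both the sheafification and the passage to germs.

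\begin{proposition}\label{model}
Charts exist, and in any chart the natural functor $\Sh_{Z}(\Omega)\to\msh_{\core}(X)$ is an equivalence.
\end{proposition}

We shall use the contact flow
\[
\Upsilon^{t}(x,q,p,z)=(\psi^{t}x,\ e^{t/2}q,\ e^{t/2}p,\ e^{t}z)
\]
on $\Omega$. It preserves $Z$, and its Hamiltonian $z+p\cdot q/2$ vanishes on $Z$. Choose a Liouville domain $X_{0}$ with completion $X$, and put
\[
\Omega_{0}=\operatorname{int}X_{0}\times\{|q|,|p|,|z|<\delta\},\qquad\Omega_{t}=\Upsilon^{t}(\Omega_{0}).
\]
The sets $\Omega_{t}$ increase with $t$. They exhaust $\Omega$ as $t\to\infty$, and form a basis of neighbourhoods of $\core$ as $t\to-\infty$.

\subsection{Existence of charts}
Let $E\subset TX\oplus\C^{a}$ represent the polarization. For large $b$ choose a real vector bundle $E'$ over $X$ with $TX\oplus E'\cong E\oplus\R^{b}$ as real bundles, and let $Q$ be the total space of $E'$. The pullback of $\lambda$ to $Q$, taken along the zero section, is an embedding $j\colon X\to T^{*}Q$ with $j^{*}\lambda_{Q}=\lambda$. We have
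\[
j^{*}T(T^{*}Q)\cong(E\oplus\R^{b})\otimes\C\cong TX\oplus\C^{k},\qquad k=a+b,
\]
and the vertical subbundle corresponds to $E\oplus\R^{b}$. For large $b$, the symplectic bundle embedding $dj$ is homotopic to the inclusion of the summand $TX$. So the symplectic normal bundle of $j$ has a trivialization for which the vertical subbundle is homotopic to $E\oplus\R^{b}$.

By the symplectic neighbourhood theorem, $j$ extends to a symplectic embedding of a neighbourhood of $X_{0}$ in $X\times T^{*}\R^{k}$. The extension is exact, because $j$ is. For small $\delta$ it therefore lifts to a contact embedding $j_{0}$ of a neighbourhood of $\overline{\Omega}_{0}$ into $T^{*}Q\times\R\subset S^{*}(Q\times\R)$. Only a compact part of $Q\times\R$ is involved, so we may replace $Q\times\R$ by a closed manifold $M$. Extend the generator of $\Upsilon$ from $j_{0}(\Omega_{0})$ to a contact vector field on $S^{*}M$, with flow $\Upsilon_{M}^{t}$. The embeddings $\Upsilon_{M}^{t}\circ j_{0}\circ\Upsilon^{-t}$ of $\Omega_{t}$ extend one another, and their union is a chart.

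\subsection{Gluing along a hypersurface}
For compact $A\subset\core$ put $\mathcal{C}(A)=\varinjlim_{O\supset A}\Sh_{Z}(O)$, where $O$ runs over neighbourhoods in $\Omega$. The next proof is a version of Guillermou's doubling construction \cite{Gu}, which is developed for isotropic supports in \cite{NS,KL}. It uses only that $Z$ lies in the hypersurface $\{z=0\}$, which is transverse to the Reeb field.

\begin{lemma}\label{gluing}
Let $A_{1},A_{2}\subset\core$ be compact, $A_{0}=A_{1}\cup A_{2}$ and $A_{12}=A_{1}\cap A_{2}$. Then
\[
\mathcal{C}(A_{0})\to\mathcal{C}(A_{1})\times_{\mathcal{C}(A_{12})}\mathcal{C}(A_{2})
\]
is an equivalence.
\end{lemma}
\begin{proof}
Let $O_{1},O_{2}$ be neighbourhoods of $A_{1},A_{2}$, and put $O_{0}=O_{1}\cup O_{2}$ and $O_{12}=O_{1}\cap O_{2}$. For each index $\bullet\in\{0,1,2,12\}$, the sets $O_{\bullet}$ so obtained are cofinal among the neighbourhoods of $A_{\bullet}$.

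Choose $0\le f_{12}\le1$, compactly supported in $O_{12}$ and equal to $1$ on a neighbourhood $V$ of $A_{12}$. Put $f_{1}=\chi_{1}(1-f_{12})$, where $\chi_{1}\ge0$ is compactly supported in $O_{1}\setminus A_{2}$ and equals $1$ near $A_{1}\setminus V$. Define $f_{2}$ symmetrically. Then $f_{i}+f_{12}=1$ near $A_{i}$, for $i=1,2$. Regard $f_{1},f_{2},f_{12}$ as contact Hamiltonians for $\alpha$. Let $\varphi^{s}_{1},\varphi^{s}_{2},\varphi^{s}_{12}$ be their flows, and let $\K_{1},\K_{2},\K_{12}$ be the functors of Lemma \ref{gks} at a small negative time $-\epsilon$. Using continuation maps, define endofunctors of $\Sh(\Omega)$ by
\[
D_{12}=\cone(\K_{12}\to\id),\quad D_{i}=\cone(\K_{i}\K_{12}\to\id)\ \ (i=1,2),\quad D_{0}=D_{1}\times_{D_{12}}D_{2}.
\]
They form a cartesian square under $\id$, with the following properties.

(a) \emph{If $SS(E)\cap O_{\bullet}=\varnothing$, then $\Hom(E,D_{\bullet}G)=0$.} This follows from Lemma \ref{orthogonal}. Consequently $\Hom_{\Sh(\Omega)}(F,D_{\bullet}G)=\Hom_{\Sh(O_{\bullet})}(F,D_{\bullet}G)$ for all $F$.

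(b) \emph{The map $D_{1}G\to D_{12}G$ is an isomorphism near $A_{2}$, the map $D_{2}G\to D_{12}G$ is an isomorphism near $A_{1}$, and $D_{12}$ factors through $\Sh(O_{12})$.} This follows from Lemma \ref{stationary}.

(c) \emph{If $SS(G)\cap O_{\bullet}\subset Z$, then $G\to D_{\bullet}G$ is an isomorphism near $A_{\bullet}$.} For $\bullet=1$ we must show that $SS(\K_{1}\K_{12}G)$ misses $A_{1}$, or equivalently that $\varphi_{12}^{\epsilon}\varphi_{1}^{\epsilon}(A_{1})$ misses $SS(G)$. Near $A_{1}$ the two vector fields add up to the Reeb field $\partial_{z}$. So for small $\epsilon$ this set lies in $O_{1}$ and has $z=\epsilon+O(\epsilon^{2})>0$, as required. The cases $\bullet=2,12$ are the same, and the case $\bullet=0$ then follows from (b).

We prove full faithfulness. Let $F,G\in\Sh(\Omega)$ have microsupport in $Z$ on $O_{0}$. Write $\Hom_{A}$ for the colimit of $\Hom_{\Sh(O)}$ over the neighbourhoods $O$ of $A$. By (c), the map of squares $\Hom_{\Sh(O_{\bullet})}(F,G)\to\Hom_{A_{\bullet}}(F,G)$ factors through the square $\Hom_{\Sh(O_{\bullet})}(F,D_{\bullet}G)$. This square is cartesian by (a), so the map is zero on total fibres. The total fibre of the target is the filtered colimit of the total fibres of the sources, and hence vanishes.

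We prove essential surjectivity. For small $O_{1},O_{2}$, an object of the fibre product is given by $G_{1},G_{2}\in\Sh(\Omega)$ with $SS(G_{i})\cap O_{i}\subset Z$, and an isomorphism $u\colon G_{1}\to G_{2}$ in $\Sh(O_{12})$. By (b), $u$ gives an isomorphism $D_{12}G_{1}\cong D_{12}G_{2}$ in $\Sh(\Omega)$. Put
\[
G=D_{1}G_{1}\times_{D_{12}G_{2}}D_{2}G_{2}.
\]
By (b) and (c), the maps $G\to D_{i}G_{i}\leftarrow G_{i}$ are isomorphisms near $A_{i}$. Near $A_{12}$, the resulting isomorphism $G_{1}\cong G_{2}$ is $u$, by naturality of $\id\to D_{12}$.
\end{proof}

\subsection{The global description}
\begin{proof}[End of the proof of Proposition \ref{model}]
We have $\mathcal{C}(\varnothing)=0$, and $\mathcal{C}(A)$ is the colimit of $\mathcal{C}(A')$ over the compact neighbourhoods $A'$ of $A$ in $\core$. By Lemma \ref{gluing} and \cite[Theorem 7.3.4.9]{Lu}, the categories $\mathcal{C}(A)$ are thus the sections over compact sets of a sheaf on $\core$. The natural map from this sheaf to $\msh_{Z}|_{\core}$ is an equivalence on stalks. Since $\core$ has finite covering dimension, it is an equivalence \cite[\S\S7.2.1, 7.2.3]{Lu}. Therefore
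\[
\msh_{\core}(X)=\mathcal{C}(\core)=\varinjlim_{t\to-\infty}\Sh_{Z}(\Omega_{t}).
\]
On the other hand, $\Sh_{Z}(\Omega)=\varprojlim_{t\to\infty}\Sh_{Z}(\Omega_{t})$ by Lemma \ref{formal}. It remains to see that each restriction $\Sh_{Z}(\Omega_{t})\to\Sh_{Z}(\Omega_{t-1})$ is an equivalence.

Take $\varphi_{s}=\Upsilon^{\beta(s)}$, where $\beta\colon\R\to[-1,0]$ is smooth with $\beta(0)=0$ and $\beta(1)=-1$. Then $\K^{1}$ induces an equivalence $\Sh_{Z}(\Omega_{t})\to\Sh_{Z}(\Omega_{t-1})$. If $SS(F)\cap\Omega_{t}\subset Z$, then $\varphi_{s}(SS(F))\cap\Omega_{t-1}\subset Z$ for all $s$, and the Hamiltonian vanishes there. By Lemma \ref{stationary}, this equivalence is isomorphic to the restriction.
\end{proof}

\section{Tamarkin categories and their traces}\label{tamarkin}

\subsection{Basic setup}
We recall some material from \cite{Ta} and \cite[\S\S2--5]{KSZ}. For a manifold $N$ and a subset $U\subset T^{*}N$, put
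\[
\tilde U=\{(x,t;\xi,\tau):\tau>0,\ (x,\xi/\tau)\in U\}\subset T^{*}(N\times\R).
\]
For $U$ open and $Y\subset U$ closed, put $\T(U)=\Sh(\tilde U)$ and $\T_{Y}(U)=\Sh_{\tilde Y}(\tilde U)$. We write $\T$ for the category of a point, so that $\T(T^{*}N)=\Sh(N)\otimes\T$. The left adjoint in (S1) identifies $\T(T^{*}N)$ with the sheaves on $N\times\R$ which are fixed by convolution with $\kk_{[0,\infty)}$, and we always use these representatives. They have microsupport in $\{\tau\ge0\}$.

Convolution makes $\T$ symmetric monoidal. The categories $\T_{Y}(U)$ and the left adjoints in (S1) are $\T$-linear, and $\kk_{[a,\infty)}$ acts by the translation $T_{a}$. A function $G$ on $U$ with complete Hamiltonian flow gives the complete contact Hamiltonian $\tau G(x,\xi/\tau)$ on $\tilde U$. The functors of Lemma \ref{gks} for this Hamiltonian are $\T$-linear. We denote them by $\K_{G}^{s}$, and put $\K_{G}=\K^{1}_{G}$. For $G=1$, the movie of $F$ is the family $T_{s}F$. Its colimit as $s\to\infty$ is zero, because $\varinjlim\kk_{[s,\infty)}=0$.

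Let $N$ be closed, of dimension $d$. The $\T$-linear endofunctors $\Psi$ of $\T(T^{*}N)$ are given by kernels $\mathcal{K}\in\Sh(N\times N)\otimes\T$, and their trace over $\T$ is
\[
\Tr(\Psi)=\pi_{!}\Delta^{*}\mathcal{K}\in\T.
\]
Here $\Delta\colon N\times\R\to N\times N\times\R$ is the diagonal and $\pi$ is the projection to $\R$. Let $\iota$ be the inclusion of $\T_{Y}(T^{*}N)$ and $\iota^{*}$ its left adjoint. Then $\T_{Y}(T^{*}N)$ is dualizable over $\T$, and the trace of an endofunctor $\Psi$ of it equals that of $\iota\Psi\iota^{*}$. We put $\Theta_{Y}=\Tr(\iota\iota^{*})\in\T$.

\subsection{Compact supports}

\begin{lemma}\label{excision}
If $Y\subset U$ is compact, then $\T_{Y}(T^{*}N)\to\T_{Y}(U)$ is an equivalence.
\end{lemma}
\begin{proof}
Let $Y'=T^{*}N\setminus U$. Choose $\rho\ge0$, compactly supported in $U$ and equal to $1$ near $Y$. For $F\in\T_{Y\cup Y'}(T^{*}N)$ put $F_{\infty}=\varinjlim_{s}\K_{\rho}^{s}F$. The map $F\to F_{\infty}$ is an isomorphism near $Y'$, by Lemma \ref{stationary}. Over $U$, the movie of $F$ is also a movie for the Hamiltonian $1$, so $F_{\infty}$ vanishes on $U$. Hence $\fib(F\to F_{\infty})$ lies in $\T_{Y}(T^{*}N)$ and agrees with $F$ on $U$. This proves essential surjectivity.

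If $F\in\T_{Y}(T^{*}N)$, then $F_{\infty}=0$, so $F=\varinjlim\fib(F\to\K^{s}_{\rho}F)$. By Lemma \ref{orthogonal}, $F$ is left orthogonal to $\T_{Y'}(T^{*}N)$. This proves full faithfulness.
\end{proof}

The following is a counterpart, for compact sets, of the Calabi--Yau property proved for open sets in \cite{KSZ}.

\begin{lemma}\label{duality}
For $J\in\T$ and $\Psi\in\End_{\T}(\T(T^{*}N))$ there is a natural map
\begin{equation}\label{cy}
\Hom_{\T}(J,\Tr\Psi)[-d]\to\Hom(J\cdot\id,\Psi).
\end{equation}
It is an isomorphism if $\Psi$ takes values in $\T_{Y}(T^{*}N)$ for a compact set $Y$. Consequently, for compact $Y$, the functor $\T\to\End_{\T}(\T_{Y}(T^{*}N))$, $J\mapsto J\cdot\id$, has right adjoint $\Tr[-d]$.
\end{lemma}
\begin{proof}
The kernel of $J\cdot\id$ is $\Delta_{*}\pi^{*}J$, so the right side of \eqref{cy} is $\Hom(J,\pi_{*}\Delta^{!}\mathcal{K})$. The map is induced by $\Delta^{*}\mathcal{K}[-d]\to\Delta^{!}\mathcal{K}$; there is no orientation sheaf, as $\kk=\mathbb{F}_{2}$. By \cite[Proposition 5.4.13]{KS}, it is an isomorphism if $SS(\mathcal{K})$ contains no covector $(\xi_{1},\xi_{2},\tau)$ with $\tau=0$ and $\xi_{2}\neq0$.

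Suppose that $\Psi$ takes values in $\T_{Y}(T^{*}N)$. Then $\mathcal{K}\in\Sh(N)\otimes\T_{Y}(T^{*}N)$, so $\xi_{2}/\tau\in Y$ on $SS(\mathcal{K})\cap\{\tau>0\}$. Let $v$ be a vector field on $N$ with flow $g_{s}$, and let $R\ge\max_{\xi\in Y}|\xi(v)|$. Pull $\mathcal{K}$ back by the submersion
\[
(x_{1},x_{2},t,s)\mapsto(x_{1},g_{-s}x_{2},t-Rs)
\]
to a sheaf $\mathcal{K}'$. A covector of $SS(\mathcal{K})$ gives covectors of $SS(\mathcal{K}')$ with $\sigma=-\xi_{2}(v)-R\tau$. Thus $\sigma\le0$ on $SS(\mathcal{K}')\cap\{\tau>0\}$. Since $\mathcal{K}'$ is fixed by convolution with $\kk_{[0,\infty)}$, Lemma \ref{formal}(i) shows that it lies in
\[
\T(T^{*}(N\times N))\otimes\Sh_{\{\sigma\le0\}}(T^{*}\R)\ \subset\ \Sh(N\times N\times\R)\otimes\Sh_{\{\sigma\le0\}}(T^{*}\R).
\]
So $\sigma\le0$ on all of $SS(\mathcal{K}')$, and $\xi_{2}(v)+R\tau\ge0$ on all of $SS(\mathcal{K})$. As $v$ is arbitrary, $\tau=0$ forces $\xi_{2}=0$.

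The last assertion follows, because $\Hom(J\cdot\id,\Psi)=\Hom(J\cdot\id,\iota\Psi\iota^{*})$ for an endofunctor $\Psi$ of $\T_{Y}(T^{*}N)$.
\end{proof}

\subsection{The product with a ball}
Fix a chart $\Omega\subset S^{*}M$, and put $m=k+1$, so that $\dim M=n+m$. The open cone $\hat\Omega\subset T^{*}M$ over $\Omega$ is the symplectization $(\Omega\times\R,e^{u}\alpha)$. The map
\[
(x,q,p,z,u)\mapsto\big(\psi^{u}x;\ (q,u),\ (e^{u}p,-e^{u}z)\big)
\]
is an exact symplectomorphism
\begin{equation}\label{coordinates}
\hat\Omega\cong X\times T^{*}\R^{m}=X\times\C^{m}.
\end{equation}
It takes the cone over $Z$ to $\core\times\R^{m}$, where $\R^{m}$ is the zero section. Let $B=\{\pi|w|^{2}\le1\}\subset\C^{m}$. Using \eqref{coordinates} and $\R^{m}\subset S^{m}$, we regard
\[
Y=\core\times B\subset T^{*}M\qquad\text{and}\qquad B\subset T^{*}S^{m}
\]
as compact subsets of cotangent bundles of closed manifolds.

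\begin{proposition}\label{product}
There is a $\T$-linear equivalence
\[
\msh_{\core}(X)\otimes\T_{B}(T^{*}S^{m})\simeq\T_{Y}(T^{*}M).
\]
\end{proposition}
\begin{proof}
By Proposition \ref{model} and Lemma \ref{excision}, the left side is $\Sh_{Z}(\Omega)\otimes\T_{B}(T^{*}\R^{m})$. Since $\hat\Omega$ and $\core\times\R^{m}$ are conic in $T^{*}M$, Lemma \ref{formal}(i) identifies this with
\[
\T_{\core\times\R^{m}\times B}(\hat\Omega\times T^{*}\R^{m}).
\]
On $\hat\Omega\times T^{*}\R^{m}=X\times\C^{m}\times\C^{m}$ we have the complete Hamiltonian flow
\[
(x,w,w')\mapsto(x,\ w\cos s+w'\sin s,\ -w\sin s+w'\cos s).
\]
At $s=\pi/2$ it takes $\core\times\R^{m}\times B$ to $\core\times B\times\R^{m}$. By Lemmas \ref{gks} and \ref{formal}(i), our category is therefore equivalent to
\[
\T_{Y\times\R^{m}}(\hat\Omega\times T^{*}\R^{m})\simeq\T_{Y}(\hat\Omega)\otimes\Sh_{\R^{m}}(T^{*}\R^{m}).
\]
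The last factor consists of the local systems on $\R^{m}$, so it is $D(\kk)$. Finally $\T_{Y}(\hat\Omega)\simeq\T_{Y}(T^{*}M)$ by Lemma \ref{excision}.
\end{proof}

\section{Floer theory in the product manifold}\label{floer}

\subsection{Overview}
Hamiltonian vector fields are defined by $\iota_{X_{G}}\omega=-dG$, and the action of a $1$-periodic orbit $\gamma$ is $\int G\,dt-\int\gamma^{*}\lambda$. Floer cohomology includes all free homotopy classes of orbits. It is graded by the polarization, with the minimum of a small Morse function in degree $0$. On cotangent bundles we use the vertical polarization. The differential, and the continuation maps for $G\le G'$, do not decrease the action. For $a<b$ outside the action spectrum, $HF^{*}_{(a,b)}(G)$ is generated by the orbits with action in $(a,b)$, after a small perturbation near these orbits.

Let $N$ be a closed manifold of dimension $d$. For compactly supported functions $G\le G'$ on $T^{*}N$ there is also a continuation map $\K_{G}\to\K_{G'}$. We quote two theorems, written in the above conventions.

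\begin{theorem}[{\cite[Theorem 1.2]{Ku}, \cite[\S6]{KSZ}}]\label{wrapping}
Let $Y\subset T^{*}N$ be closed. Let $0\le G_{1}\le G_{2}\le\cdots$ be compactly supported in $T^{*}N\setminus Y$ and tend to infinity pointwise there. Then $\iota\iota^{*}\cong\varinjlim\K_{G_{i}}$.
\end{theorem}

\begin{theorem}[{\cite[Appendix E]{GV}, \cite[\S8]{KSZ}}]\label{comparison}
Let $G$ be compactly supported on $T^{*}N$, and let $0<a<b$ lie outside its action spectrum. Then
\[
H^{*}\Hom(\kk_{[a,b)}\cdot\id,\K_{G})\cong HF^{*}_{(a,b)}(G),
\]
compatibly with continuation maps.
\end{theorem}

For $E\in\T$ and $a<b$, put $E(a,b)=\Gamma_{c}((a,b];E)$. This functor of $E$ preserves colimits. If $E$ is locally constant near $a$ and $b$, then $E(a,b)\cong\Hom(\kk_{[a,b)},E)$ naturally. Most of this section is occupied by the proof of the following.

\begin{proposition}\label{window}
Let $X\times\C^{m}\subset T^{*}N$ be an open exact symplectic embedding which respects the gradings, and let $Y=\core\times B$. There is $\epsilon>0$ such that for $a<b$ in $(-\epsilon,\epsilon)$, outside a set of measure zero,
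\[
H^{j}(\Theta_{Y}(a,b))\cong
\begin{cases}
SH^{j+d}(X)&\text{if }a<0<b,\\
0&\text{otherwise.}
\end{cases}
\]
Here $X$ may be a point, in which case $SH^{*}(X)=\kk$.
\end{proposition}

The exceptional set is the union of $\{0\}$ and the action spectra, suitably shifted, of the countably many Hamiltonians used below.

\subsection{Reduction to the product manifold}
Fix compact neighbourhoods $U_{1}\subset\operatorname{int}U_{2}$ of $Y$ in $X\times\C^{m}$. Fix a compactly supported function $\chi\ge0$ on $T^{*}N$ with $\chi=1$ on $U_{2}$, and a metric on $N$. Choose $G_{i}$ as in Theorem \ref{wrapping}, of the following form.
\begin{itemize}
\item On $\{|\xi|\le R_{i}\}\setminus U_{1}$ it is a constant $c_{i}$. Here $\{|\xi|<R_{i}\}$ contains the support of $\chi$.
\item For $|\xi|\ge R_{i}$ it is a function of $|\xi|$ which decreases to $0$, with no critical values except $c_{i}$ and $0$. Its slope is smaller in absolute value than the length of any closed geodesic.
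\end{itemize}
Let $G_{i}'$ be the function on $X\times\C^{m}$ which equals $G_{i}$ on $U_{1}$ and $c_{i}$ elsewhere. On $X\times\C^{m}$ we use almost complex structures which outside a compact set are products of structures of contact type at infinity.

\begin{lemma}\label{local}
For small $\epsilon$ we have $H^{j}(\Theta_{Y}(a,b))\cong\varinjlim_{i}HF^{j+d}_{(a,b)}(G_{i}')$.
\end{lemma}
\begin{proof}
We first restate Theorem \ref{comparison} in terms of traces. Let $G\ge0$ be compactly supported, and let $J=\kk_{[a',b')}$ with $a'>0$. Both sides of \eqref{cy} vanish for $\Psi=\id$. By Lemma \ref{stationary}, the cone of $\id\to\K_{G}$ takes values in $\T_{\operatorname{supp}G}(T^{*}N)$. Hence \eqref{cy} is an isomorphism for $\Psi=\K_{G}$. By Theorem \ref{comparison}, $\Hom(J,\Tr\K_{G})=0$ whenever $[a',b']$ misses the spectrum, so $\Tr\K_{G}$ is locally constant on $\R_{>0}$ away from the spectrum. We obtain
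\begin{equation}\label{traceform}
H^{j}\big((\Tr\K_{G})(a',b')\big)\cong HF^{j+d}_{(a',b')}(G)
\end{equation}
for $0<a'<b'$ outside the spectrum, compatibly with continuation maps.

Since $\chi=1$ on $Y$, the functor $\K_{\chi}$ acts on $\T_{Y}(T^{*}N)$ as $T_{1}$. The function $\chi$ Poisson commutes with all $G_{i}$. So Theorem \ref{wrapping} gives $T_{1}\iota\iota^{*}\cong\varinjlim\K_{\chi+G_{i}}$, and \eqref{traceform} gives
\[
H^{j}(\Theta_{Y}(a,b))\cong\varinjlim_{i}HF^{j+d}_{(a+1,b+1)}(\chi+G_{i}).
\]

The orbits of $\chi+G_{i}$ outside $U_{1}$ have action $0$ or $c_{i}+O(1)$. For $\epsilon<1/2$ and large $i$, the generators on the right are therefore those of $HF_{(a,b)}(G_{i}')$, with the same degrees. Choose almost complex structures on $T^{*}N$ and $X\times\C^{m}$ which agree on $U_{2}$, and which on $U_{2}\setminus U_{1}$ are independent of $i$ and of all parameters. In this shell the Hamiltonian vector fields vanish, so Floer and continuation trajectories are holomorphic there. By the monotonicity lemma, a trajectory which crosses the shell has energy at least some fixed $e>0$. Trajectories between our generators have energy less than $2\epsilon$. If $2\epsilon<e$, they stay in $U_{2}$, in either manifold. The two directed systems then coincide.
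\end{proof}

\subsection{Split Hamiltonians}
It remains to replace the $G_{i}'$ by split Hamiltonians. We use an action argument of the kind found in \cite{Oa} and \cite[\S6]{Gao}. Let $r$ be the radial coordinate of $X$, extended by $0$ on the core, and put $\varrho=\pi|w|^{2}$ on $\C^{m}$. We use the radial Liouville form on $\C^{m}$, which does not change actions. Consider
\[
H=h(r)+g(\varrho)
\]
with $h$ and $g$ convex, subject to the following conditions.
\begin{itemize}
\item $h=0$ near $r=0$. For $r\ge\delta$ it has a constant slope $\mu$ which is not a Reeb period.
\item $g=0$ for $\varrho\le1+\delta$. For $\varrho\ge1+2\delta$ it has a constant slope $\nu\notin\mathbb{Z}$.
\end{itemize}
Choose an increasing sequence $H_{i}=h_{i}+g_{i}$ of such functions with $\mu_{i},\nu_{i}\to\infty$ and $\delta_{i}\mu_{i}\to0$.

For large $C$ let $\bar H=f\circ H$. Here $f(u)=u$ for $u\le C$, $f$ is constant for $u\ge C+1$, and $0\le f'\le1$. Outside a compact set, each of $G_{i}'$, $H$, $\bar H$ is the sum of a function on $X$ and a function on $\C^{m}$, both affine in the radial coordinate at infinity. The same holds for the linear homotopies between them. The maximum principle in each factor thus gives compactness for Floer trajectories and for monotone continuation trajectories.

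\begin{lemma}\label{truncate}
For large $C$, the continuation map $HF^{*}_{(a,b)}(\bar H)\to HF^{*}_{(a,b)}(H)$ is an isomorphism for all windows $(a,b)\subset(-\epsilon,\epsilon)$.
\end{lemma}
\begin{proof}
For large $C$, all $1$-periodic orbits of $H$ lie in $\{H<C\}$, where $\bar H=H$. Consider an orbit of $\bar H$ on a level $H=u\ge C$, and put $\kappa=f'(u)$. On this level $r\ge\delta$ or $\varrho\ge1+2\delta$. So either $\kappa=0$, or $\kappa\mu$ is a Reeb period, or $\kappa\nu$ is an integer. The set of periods is closed. Hence $\kappa\le\kappa_{0}<1$, with $\kappa_{0}$ independent of $C$. Also $rh'+\varrho g'\le H+C_{0}$ for a constant $C_{0}$. The action of the orbit is therefore at least
\[
C-\kappa_{0}(C+1+C_{0}),
\]
which exceeds $\epsilon$ for large $C$.

So the two complexes have the same generators, if we use the same perturbation. Near them the homotopy is constant. A continuation trajectory either is stationary, and then regular, or strictly increases the action. The continuation map is thus triangular with ones on the diagonal.
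\end{proof}

\begin{proof}[Proof of Proposition \ref{window}]
Choose an increasing sequence of truncations $\bar H_{i}$ as in Lemma \ref{truncate}, with $C_{i}\to\infty$. Both $(\bar H_{i})$ and $(G_{i}')$ are cofinal among the functions which vanish near $Y$ and are constant outside a compact set. Therefore
\[
\varinjlim HF^{*}_{(a,b)}(G_{i}')\cong\varinjlim HF^{*}_{(a,b)}(\bar H_{i})\cong\varinjlim HF^{*}_{(a,b)}(H_{i}).
\]
With split perturbations and almost complex structures, $CF^{*}(H_{i})=CF^{*}(h_{i})\otimes CF^{*}(g_{i})$, and the continuation maps are tensor products. Up to the small perturbation, all orbits of $h_{i}$ have action in $[-\delta_{i}\mu_{i},0]$, and the non-constant orbits of $g_{i}$ have action at most $-1$. We perturb the constant orbits of $g_{i}$ to a single minimum. It has degree $0$ and action close to $0$, and continuation maps preserve it.

For large $i$, the complex in the window $(a,b)$ is consequently $CF^{*}(h_{i})$ if $a<0<b$, and zero otherwise. Since $\varinjlim HF^{*}(h_{i})=SH^{*}(X)$, Lemma \ref{local} completes the proof.
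\end{proof}

\subsection{Cancelling the ball}
Proposition \ref{window} for $X$ a point and $N=S^{m}$ determines $\Theta_{B}$ near $0$. We need this in the following form.

\begin{lemma}\label{ball}
Let $a<0<b$ be small, and let $J=\kk_{[a,b)}$. For objects $\Phi_{0},\Phi$ of any presentable category $\mathcal{E}$ there is a natural isomorphism
\[
\Hom_{\mathcal{E}\otimes\T}(\Phi_{0}\otimes J,\Phi\otimes\Theta_{B})\cong\Hom_{\mathcal{E}}(\Phi_{0},\Phi)[m].
\]
\end{lemma}
\begin{proof}
An object $E\in\T$ has microsupport in $\{\tau\ge0\}$, so $\Gamma([s,s'];E)=E_{s'}$ for $s<s'$. This gives maps of stalks $E_{s'}\to E_{s}$ with fibre $E(s,s')$, and $E_{s}=\varinjlim_{s'\downarrow s}E_{s'}$. Hence these maps are determined by their values on a dense set. For $E=\Theta_{B}$, Proposition \ref{window} shows that they are isomorphisms within $(-\epsilon,0)$ and within $[0,\epsilon)$, and have fibre $\kk[m]$ across $0$. So on $I=(-\epsilon,\epsilon)$ there is a fibre sequence
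\[
\kk_{[0,\epsilon)}[m]\to\Theta_{B}|_{I}\to V_{I},
\]
where $V_{I}$ is a constant sheaf.

Regard $\mathcal{E}\otimes\T$ as a full subcategory of the $\mathcal{E}$-valued sheaves on $\R$. For such a sheaf $\mathcal{F}$,
\[
\Hom(\Phi_{0}\otimes J,\mathcal{F})=\Hom_{\mathcal{E}}\Big(\Phi_{0},\ \fib\big(\Gamma((-\epsilon,b);\mathcal{F})\to\Gamma((-\epsilon,a);\mathcal{F})\big)\Big).
\]
This fibre is $0$ for $\mathcal{F}=\Phi\otimes V_{I}$, and is $\Phi$ for $\mathcal{F}=\Phi\otimes\kk_{[0,\epsilon)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $\mathcal{S}=\msh_{\core}(X)$, $\mathcal{B}=\T_{B}(T^{*}S^{m})$ and $\mathcal{E}=\End(\mathcal{S})$. By Proposition \ref{model}, $\mathcal{S}$ is dualizable. By Proposition \ref{product} and the multiplicativity of traces,
\[
\End_{\T}(\T_{Y}(T^{*}M))\simeq\mathcal{E}\otimes\End_{\T}(\mathcal{B}),\qquad\Tr(\Phi\otimes\id_{\mathcal{B}})\cong\Tr(\Phi)\otimes\Theta_{B}.
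\]

For (i), let $J$ be as in Lemma \ref{ball}. We compute
\[
\Hom(\id_{\mathcal{S}}\otimes(J\cdot\id_{\mathcal{B}}),\ \Phi\otimes\id_{\mathcal{B}})
\]
in two ways. By Lemma \ref{duality} for $Y\subset T^{*}M$, and Lemma \ref{ball} for the category $D(\kk)$, it is
\[
\Hom_{\T}(J,\Tr(\Phi)\otimes\Theta_{B})[-n-m]\cong\Tr(\Phi)[-n].
\]
By Lemma \ref{duality} for $B\subset T^{*}S^{m}$, the functor $\T\to\End_{\T}(\mathcal{B})$ has right adjoint $\Tr[-m]$. This adjoint preserves colimits, so the adjunction persists after tensoring with $\mathcal{E}$. By Lemma \ref{ball}, the same complex is therefore
\[
\Hom_{\mathcal{E}\otimes\T}(\id_{\mathcal{S}}\otimes J,\Phi\otimes\Theta_{B})[-m]\cong\Hom(\id_{\mathcal{S}},\Phi).
\]
All these isomorphisms are natural in $\Phi$. In particular $\Hom(\id_{\mathcal{S}},-)$ preserves colimits, which is the definition of smoothness.

For (ii), we have $\Theta_{Y}\cong\Tr(\id_{\mathcal{S}})\otimes\Theta_{B}$. The embedding \eqref{coordinates} respects the gradings, by the definition of a chart. Take small generic $a<0<b$, and apply Proposition \ref{window} to $Y$ and to $B$. This gives $\Theta_{B}(a,b)=\kk[m]$ and
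\[
SH^{j+n+m}(X)\cong H^{j}(\Theta_{Y}(a,b))\cong H^{j+m}\Tr(\id_{\mathcal{S}}).
\]
Thus $SH^{*}(X)\cong HH_{n-*}(\mathcal{S})$. By (i), the latter is $HH^{*}(\mathcal{S})$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{criterion}]
A category vanishes if and only if its Hochschild cohomology does, which gives the first statement. Let $F\in\Sh_{Z}(\Omega)$ be non-zero. In the coordinates \eqref{coordinates}, $SS(F)$ is a non-empty closed subset of $\core\times\R^{m}$. It is involutive by \cite[Theorem 6.5.4]{KS}. The fibre coordinates of $T^{*}\R^{m}$ vanish on it, so it is invariant under their Hamiltonian flows \cite[Proposition 6.5.2]{KS}. Hence $SS(F)=A\times\R^{m}$ with $A\subset\core$ closed and involutive. Since $SS(F)$ is conic in $T^{*}M$, the set $A$ is invariant under $\psi^{t}$.
\end{proof}

\section{Liouville manifolds with vanishing wrapped Fukaya category}\label{vanishing}

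\subsection{The construction}
Take a matrix in $SL_{2}(\mathbb{Z})$ with eigenvalues $e^{\pm\nu}$, $\nu>0$. Let it act on the first factor of $T^{n}=T^{2}\times T^{n-2}$. In suitable linear coordinates, its cotangent lift is
\[
(q_{1},q_{2},q'';p_{1},p_{2},p'')\mapsto(e^{-\nu}q_{1},e^{\nu}q_{2},q'';e^{\nu}p_{1},e^{-\nu}p_{2},p'').
\]
It generates a free and proper action on $\{p_{1}>0\}\subset T^{*}T^{n}$ which preserves $\lambda=p\,dq$. On the quotient we have the functions
\[
r=\big((p_{1}p_{2})^{2}+|p''|^{4}\big)^{1/4},\qquad\theta=\nu^{-1}\log p_{1}\in\R/\mathbb{Z}.
\]
The function $r$ is proper and homogeneous of degree one, so $X_{0}=\{r\le1\}$ is a Liouville domain. For $n=2$ it is the torus bundle domain of \cite{Ge,Mi}.

The symplectic frame
\[
(p_{1}^{-1}\partial_{q_{1}},\,p_{1}\partial_{p_{1}}),\qquad(p_{1}\partial_{q_{2}},\,p_{1}^{-1}\partial_{p_{2}}),\qquad(\partial_{q_{j}},\,\partial_{p_{j}})\quad(j\ge3)
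\]
descends to $X_{0}$. We twist it by rotating the first complex line through the angle $2\pi\theta$, and give $X_{0}$ the polarization of the twisted frame. Let $\vartheta_{0}\in\R/\mathbb{Z}$ be the phase $\frac{1}{2\pi}\arg\det^{2}$ of a Lagrangian plane in the original frame. Its phase in the twisted frame is
\[
\vartheta=\vartheta_{0}-2\theta.
\]
A grading of a Lagrangian submanifold is a real lift of $\vartheta$.

For $n=2,3$, let $X$ be the completion of $X_{0}$. For $n\ge4$, first attach Weinstein $2$-handles along isotropic circles in $\partial X_{0}$ which generate $\pi_{1}(X_{0})$. The obstruction to extending the twisted frame over a handle lies in $\pi_{1}U(n)=\mathbb{Z}$. It can be changed arbitrarily by changing the trivialization of the symplectic normal bundle of the attaching circle, and we choose it to be zero. The completion $X$ is then polarized and simply connected. Its core is the union of $\{r=0\}$ and the $2$-dimensional stable manifolds of the new critical points.

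The closed Reeb orbits on $\partial X_{0}$ are non-constant straight loops in the tori $\{p=\mathrm{const}\}$. These tori are $\pi_{1}$-injective in $X_{0}$, so the orbits are not contractible. Hence the contractible summand of $SH^{*}(X_{0})$ is $H^{*}(X_{0})\neq0$. The Viterbo restriction $SH^{*}(X)\to SH^{*}(X_{0})$ is unital, so $SH^{*}(X)\neq0$.

\subsection{An index estimate}
Let $L\subset X$ be a graded exact Lagrangian submanifold, closed or cylindrical at infinity. Put $L_{t}=\psi^{-t}(L)$ for $t\ge0$, graded by continuity. The twist makes the grading of $L_{t}$ drift near $\{r=0\}$. The use of grading shifts to constrain Floer cohomology goes back to Seidel \cite{Se1}.

\begin{lemma}\label{index}
For large $t$ the following holds. Let $h(r)$ be any smooth function on $\{r\le e^{-t}\}$ which is constant near $r=0$. Then after any sufficiently small non-degenerate perturbation, no time-one chord of $h(r)$ from $L_{t}$ to $L$ in this region has degree $0$.
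\end{lemma}
\begin{proof}
Consider a path of linear conformally symplectic maps which start at the identity and preserve $\R^{n}\subset\C^{n}$. The image of a Lagrangian plane meets $\R^{n}$ in constant dimension. So no eigenvalue of the associated symmetric unitary matrix crosses $1$, and the phase of the image changes by at most $n$.

This applies to $\vartheta_{0}$, both along the Liouville flow in $X_{0}$ and along the flow of $h(r)$, because both preserve the span of the $\partial_{q_{j}}$. The function $\theta$ grows at the rate $1/\nu$ along the first flow, and is constant along the second.

A chord starts at a point $\psi^{-t}(y)$, where $y$ lies in the compact set $L\cap X_{0}$. The lifted phase of $L_{t}$ at this point is therefore $2t/\nu+O(1)$, and it remains so after transport along the chord. The lifted phase of $L$ at the end of the chord is $O(1)$. These bounds do not depend on $t$ or $h$. Up to sign and a bounded error, the degree of a chord is the difference of these two phases \cite{Se1}.
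\end{proof}

\subsection{Vanishing}
The last step is the usual mechanism relating bounded spectral invariants to the vanishing of wrapped Floer cohomology, as in \cite{Ma,Go}.

\begin{proof}[Proof of Theorem \ref{example}]
We must show that $HW^{*}(L,L)=0$. Let $f$ be a primitive of $\lambda|_{L}$. It is locally constant at infinity, hence bounded. Give $L_{t}$ the primitive $e^{-t}f\circ\psi^{t}$. The Lagrangians $L_{t}$ agree outside a compact set, and the pullback of $\lambda$ under $(y,t)\mapsto\psi^{-t}(y)$ is
\[
d(e^{-t}f)+e^{-t}f\,dt.
\]
So moving a boundary condition from $L_{t}$ to $L_{t'}$ gives an isomorphism of Floer cohomology whose chain map lowers the action by at most $\max|f|$. This bound holds for all $t,t'\ge0$ and all Hamiltonians.

Fix $t$ as in Lemma \ref{index}. Fix a Hamiltonian $H_{\infty}$ which vanishes on a large Liouville domain and has small positive slope at infinity. For $s>0$ choose $H_{s}$ as follows.
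\begin{itemize}
\item On $\{r\le e^{-t}\}$ it is a function of $r$, equal to $0$ near $r=0$ and to $s$ near $r=e^{-t}$.
\item Elsewhere it is $s+H_{\infty}$.
\end{itemize}
By Lemma \ref{index}, all generators of $CF^{0}(L_{t},L;H_{s})$ come from the second region. They have action at least $s-C$. Here and below, $C$ denotes constants independent of $s$.

Next we arrange that $H_{s}\le0$ near the whole core. This is already so if there are no handles. Otherwise, let $S$ be the part of the core outside a small open neighbourhood of $\{r=0\}$ on which $H_{s}=0$. It is a compact subset of a union of $2$-dimensional discs. Under the flow of $H_{s}$ for times in $[-1,0]$, it sweeps out a compact set of dimension at most $3$. Since $n+3<2n$, an arbitrarily small Hamiltonian perturbation of $L_{t}$ avoids this set. The time-one trajectories which start on the perturbed $L_{t}$ then avoid a neighbourhood of $S$. Subtract from $H_{s}$ a large bump function supported in that neighbourhood. This does not change the chords, their degrees or their actions, and now $H_{s}\le0$ near the core.

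Choose a Liouville domain $D$ with completion $X$, so small that $H_{s}\le0$ on a neighbourhood of $D$. Choose $t'$ so large that $L'=L_{t'}$ is cylindrical outside $D$. Moving both boundary conditions to $L'$, we see that every class in $HF^{0}(L',L';H_{s})$ is represented by generators of action at least $s-C$.

Let $H'\ge H_{s}$ vanish on $D$, and outside $D$ be a convex function $h$ of the radial coordinate $\rho$ of $X$, linear at infinity. Since $h-\rho h'\le0$, all generators of $CF^{*}(L',L';H')$ have action at most $C$. Continuation maps do not decrease the action. So for large $s$ the map
\[
HF^{0}(L',L';H_{s})\to HF^{0}(L',L';H')
\]
is zero. But $H_{s}$ has positive slope at infinity, so the unit of $HW^{*}(L',L')$ comes from $HF^{0}(L',L';H_{s})$. The unit therefore vanishes, and $HW^{*}(L,L)\cong HW^{*}(L',L')=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{failure}]
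The Hochschild groups of $\W(X)$ vanish, while $SH^{*}(X)\neq0$. By Corollary \ref{criterion}, $\msh_{\core}(X)\neq0$. The diagonal is a graded exact cylindrical Lagrangian in $X^{-}\times X$. Its wrapped Floer cohomology for split Hamiltonians is $SH^{*}(X)$ \cite{Gan}, and this agrees with its ordinary wrapped Floer cohomology by \cite[Theorem 1.1]{Gao}. So it is a non-zero object of $\W(X^{-}\times X)$.
\end{proof}

\subsection{Further questions}
We have proved the isomorphisms of Theorem \ref{main}(ii) only additively. It is natural to expect that they respect the products, and that they identify loop rotation with the circle action on traces studied in \cite{LZ}. It would also be desirable to allow other coefficients, and to replace the stable polarization by general Maslov data in the sense of \cite{NS}. Finally, the proof of Theorem \ref{example} depends on the $\mathbb{Z}$-grading. We do not know whether a Liouville manifold with non-zero symplectic cohomology must contain an ungraded exact Lagrangian with non-zero wrapped Floer cohomology.

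\end{document}
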